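\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Ps}{\mathcal P}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\M}{\mathsf M}
\newcommand{\ent}{\mathsf{ent}}
\newcommand{\Ent}{\mathsf{Ent}}
\newcommand{\one}{\mathbf 1}
\newcommand{\e}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\dd}{\mathrm d}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title{The Gibbs variational principle for classical and quantum Coulomb gases}
\author{Claude}
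\date{Autonomous unpublished manuscript}

\begin{abstract}
The jellium is a gas of point charges in a uniform neutralizing background. We consider it in $\R^d$ with the Coulomb, logarithmic or Riesz interaction of exponent $\max(0,d-2)\le s<d$. At every temperature, we prove that a stationary state of finite energy solves the Dobrushin--Lanford--Ruelle equations if and only if it minimizes the specific free energy. In this range of exponents, the equivalence was previously known for the one-dimensional log-gas. For $d\le3$ we also prove it for tempered states of the quantum gas with Maxwell--Boltzmann statistics, where the Feynman--Kac formula turns particles into Brownian loops. The proof screens the loops in a large ball and exchanges them for those of a competing state.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The jellium, or one-component plasma, consists of equal point charges that repel each other and move in a uniform background of the opposite sign. Its equilibrium in infinite volume can be described in two ways. A \emph{Gibbs state} has prescribed conditional laws in bounded regions, given by the Dobrushin--Lanford--Ruelle (DLR) equations. A \emph{minimizer} is a stationary state of least free energy per unit volume. The Gibbs variational principle asserts that the two notions coincide for stationary states.

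For lattice systems with summable interactions the principle goes back to Lanford and Ruelle \cite{LR}; see \cite[Chapter 15]{Geo}. Continuum versions for short-range interactions are in \cite{Geo95,Der}, and a version on path space is in \cite{DPRZ}. These proofs use that a large box interacts with its exterior only to subvolume order. For Coulomb forces this can fail: a layer of charge on the boundary carries an energy proportional to the volume.

For long-range gases the two descriptions were developed separately. Lebl\'e and Serfaty \cite{LS} identified the specific free energy as the rate function of a process-level large deviation principle. Erbar, Huesmann and Lebl\'e \cite{EHL} showed that it has a unique minimizer for the one-dimensional log-gas. DLR equations were derived for limits of finite systems in \cite{DHLM} for the same gas, in \cite{DV} for Riesz gases with $d-1<s<d$, and in \cite{Leb24} for the planar Coulomb gas. The review \cite{Lew} gives further background. Recently, Chabredier and Lebl\'e \cite{CL} proved the variational principle for the one-dimensional log-gas; see also \cite{Ass} on uniqueness for its DLR equations. They point out that the principle had not been established for continuum systems with long-range forces, including Coulomb and Riesz gases.

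In the quantum setting, the Feynman--Kac formula represents each particle by a Brownian loop, and loops interact at equal times \cite{Gin,BM}. Hirsch, Jansen and Jung \cite{HJJ} carried the approach of \cite{LS} over to such loops, for smeared charges on a quasi-one-dimensional strip. They define the energy by averaging over time slices and randomness before passing to infinite volume. They control long loops by entropy, and they realize screened configurations through a coupling. They do not study the DLR equations.

In this work we use these ideas to prove the variational principle. The classical result holds in every dimension and for the whole range of exponents of \cite{LS}. In particular it covers the Coulomb gases in dimensions two and three. The quantum result holds for $d\le3$, with point charges. We do not treat Bose or Fermi statistics, or exponents $s<d-2$.

Section \ref{sec:model} introduces the model and states the result. Section \ref{sec:top} shows that minimizers are Gibbs states, and reduces the converse to a comparison inequality. Sections \ref{sec:est}--\ref{sec:comp} prove that inequality. Appendix \ref{app:field} relates our definitions to those in the literature.

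\section{Model definition and main results}\label{sec:model}

Fix $d\ge1$, $\beta>0$ and $\max(0,d-2)\le s<d$, and put $\alpha:=d-s\in(0,2]$. The interaction is
\[
g(x):=|x|^{-s}\quad(s>0),\qquad g(x):=-\log|x|\quad(s=0).
\]
The Coulomb case is $\alpha=2$. We write $B_R$ for the ball of radius $R$ around the origin, $\square:=[0,1)^d$, $\langle k\rangle:=1+|k|$ and $\hat f(k):=\int f(x)e^{-ik\cdot x}\dd x$. A finite signed measure is \emph{neutral} if its total mass is zero.

\subsection{Decomposition into scales}
We use a smooth form of the decomposition of Fefferman and de la Llave \cite{FL}. Let $\phi\in C_c^\infty(B_{1/2})$ be radial and nonnegative, and let $\Phi:=\phi*\phi$. For $r\ge1$ set
\[
v_r(x):=\int_0^r\Phi(x/\rho)\rho^{-s-1}\dd\rho,\qquad u_r:=g-v_r .
\]
Normalize $\phi$ so that $v_\infty=g$ if $s>0$, and $\Phi(0)=1$ if $s=0$. Then $v_r$ is nonnegative, integrable and supported in $B_r$, and $u_r$ extends smoothly to $\R^d$. Define $\hat u_r(k):=\int_r^\infty\hat\Phi(\rho k)\rho^{\alpha-1}\dd\rho$, so that $\hat u_r(0)=\infty$. For every $j$,
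\begin{equation}\label{eq:uhat}
0\le\hat u_r(k)\le C_j|k|^{-\alpha}\langle rk\rangle^{-j},\qquad \hat u_1(k)\ge c|k|^{-\alpha}\ \text{ for }|k|\le1 .
\end{equation}
If $\mu$ is neutral with compact support, then $\langle\mu,u_r*\mu\rangle=(2\pi)^{-d}\int\hat u_r|\hat\mu|^2$.

\subsection{Configuration space}
A \emph{loop} is a continuous path $b:[0,1]\to\R^d$ with $b(1)=b(0)$. Its \emph{root} is $b(0)$. Fix $\lambda\ge0$. Let $\M$ be the measure on loops under which the root has Lebesgue distribution and $b-b(0)$ is $\lambda$ times an independent standard Brownian bridge. Quantum particles of unit mass correspond to $\lambda=\hbar\sqrt\beta$. For $\lambda=0$ we allow only constant loops and obtain the classical gas.

A \emph{configuration} $\om$ is a collection of loops with locally finite roots. Its time slices and their net charges are
\[
\om_t:=\sum_{b\in\om}\delta_{b(t)},\qquad \nu_t:=\om_t-\dd x .
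\]
Let $\Ps$ be the set of laws of configurations that are invariant under all translations and have intensity one. The symbol $\sum_\square$ denotes a sum over loops rooted in $\square$. By stationarity, the mean of a sum of translation-invariant terms over $\{b:b(t)\in\square\}$ does not depend on $t$.

We measure the size of a loop by
\[
\psi(b):=1+\inf\{\operatorname{length}(\gamma):\ \gamma:[0,1]\to\R^d\text{ continuous},\ \|\gamma-b\|_\infty<1\}.
\]
Note that $|b(t)-b(0)|\le2\psi(b)$.

\subsection{Entropy}
Let $\Pi$ be the Poisson process with intensity $\M$, and let $P_D$ be the law under $P$ of the loops rooted in $D$. Write $\Ent$ for relative entropy. The \emph{specific entropy} $\ent(P)$ is the limit, and also the supremum, of $|D|^{-1}\Ent(P_D|\Pi_D)$ over growing cubes $D$. We give $\Ps$ the topology generated by the means of bounded measurable functions of the loops rooted in bounded sets. We use three standard facts.
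\begin{itemize}
\item[(E1)] If $D$ is a finite union of unit lattice cubes, then $\Ent(P_D|\Pi_D)\le|D|\,\ent(P)$. This is the chain rule in lexicographic order.
\item[(E2)] The function $\ent$ is lower semicontinuous, and its sublevel sets in $\Ps$ are compact \cite[Proposition 2.6]{GZ}.
\item[(E3)] The value $\ent(P)$ is the average of $\ent$ over the ergodic components of $P$ \cite[Theorem 15.20]{Geo}.
\end{itemize}

\subsection{Energy}
For $P\in\Ps$ put
\[
V_r(P):=\frac12\int_0^1\E_P\sum_\square\sum_{b'\in\om\setminus\{b\}}v_r(b(t)-b'(t))\,\dd t,\qquad
W_r(P):=V_r(P)-\frac12\int v_r-\frac12u_r(0).
\]
Suppose that $V_1(P)<\infty$. Then $\int_0^1\E\,\om_t(\square)^2\dd t<\infty$. So for almost every $t$ there is a spectral measure $S_t$ with $\E|\langle\nu_t,f\rangle|^2=\int|\hat f|^2\dd S_t$ for all Schwartz functions $f$. As for any stationary random measure, the $S_t$-mass of a unit ball is at most $C\,\E|\nu_t|(\square)^2$, wherever the ball lies. For $r<r'$, the function $v_{r'}-v_r$ is smooth and compactly supported, and
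\[
W_{r'}(P)-W_r(P)=\frac12\int_0^1\!\!\int\widehat{(v_{r'}-v_r)}\,\dd S_t\,\dd t\ge0 .
\]
Hence we can define the \emph{specific energy} by
\begin{equation}\label{eq:W}
W(P):=\lim_{r\uparrow\infty}W_r(P)=W_1(P)+\frac12\int_0^1\!\!\int\hat u_1\,\dd S_t\,\dd t .
\end{equation}
If $V_1(P)=\infty$, then $W(P)=\infty$. The \emph{free energy} is
\[
\F(P):=\beta W(P)+\ent(P).
\]
For $\lambda=0$ this is the functional of \cite{LS}, up to normalization; see Appendix \ref{app:field}. For $\lambda>0$ it is the analogue, for point charges in the whole space, of the functional of \cite{HJJ}.

\begin{definition}[Tempered states]
A law $P\in\Ps$ is \emph{tempered} if $W(P)<\infty$ and $\E_P\sum_\square\psi(b)^2<\infty$.
\end{definition}

For $\lambda=0$ this just means finite energy. In general, $\F(P)<\infty$ implies that $P$ is tempered (Lemma \ref{lem:range}).

\subsection{DLR equations}
The potential of an infinite configuration is defined only up to a constant, and its sum converges only conditionally. The following lemma is proved in Section \ref{sec:est}.

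\begin{lemma}[Long-range potential]\label{lem:U}
Let $P$ be tempered and $r\ge1$. As $r'\to\infty$, the functions
\[
x\mapsto\big((u_r-u_{r'})*\om_t\big)(x)-\big((u_r-u_{r'})*\om_t\big)(0)
\]
converge in $L^2(P\otimes\dd t;C^j(\overline{B_L}))$ for all $j$ and $L$. We denote the limit by $U_{r,t}$.
\end{lemma}

A \emph{window} $\La=\La_L$ is the set of all loops contained in $B_L$. Put $\om_\La:=\om\cap\La$ and $n:=\#\om_\La$. Let $\G$ be the $\sigma$-algebra generated by $n$ and $\om\setminus\La$. Let $\M_\La$ be the normalized restriction of $\M$ to $\La$. For a collection $\xi$ of $n$ loops in $\La$, set
\[
H^r(\xi|\om):=\int_0^1\Big(\sum_{\{b,b'\}\subset\xi}v_r(b(t)-b'(t))+\sum_{b\in\xi}\sum_{b'\in\om\setminus\La}v_r(b(t)-b'(t))\Big)\dd t .
\]
Let $U_t^{\rm ext}$ be the limit in Lemma \ref{lem:U} for $r=1$, with $\om\setminus\La$ in place of $\om$. It exists because $\nabla u_{r'}\to0$ locally uniformly. The Hamiltonian in the window is
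\[
H(\xi|\om):=H^1(\xi|\om)+\int_0^1\Big(\sum_{\{b,b'\}\subset\xi}u_1(b(t)-b'(t))+\sum_{b\in\xi}U^{\rm ext}_t(b(t))\Big)\dd t .
\]
For fixed $\xi$ it depends only on $\om\setminus\La$. Up to a term independent of $\xi$, it is the energy of $\xi$ in the field of the exterior loops and the background; see Appendix \ref{app:field}.

Put $\mu_t:=\xi_t-(\om_\La)_t$, which is neutral. Expanding the square shows that, for every $r\ge1$, the cost $\Delta:=H(\xi|\om)-H(\om_\La|\om)$ of replacing $\om_\La$ by $\xi$ is
\begin{equation}\label{eq:Delta}
\Delta=H^r(\xi|\om)-H^r(\om_\La|\om)+\int_0^1\Big(\langle\mu_t,U_{r,t}\rangle+\frac12\langle\mu_t,u_r*\mu_t\rangle\Big)\dd t .
\end{equation}

\begin{definition}[Gibbs states]
A tempered law $P$ is a \emph{Gibbs state} if, for every window, the conditional law of $\om_\La$ given $\G$ is
\[
G(\dd\xi|\om):=Z(\om)^{-1}e^{-\beta H(\xi|\om)}\,\M_\La^{\otimes n}(\dd\xi).
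\]
\end{definition}

These are the canonical DLR equations, as in \cite{DHLM,Leb24}. One has to condition on $n$, since the exterior may determine it.

\subsection{Main result: variational principle}

\begin{theorem}[Gibbs variational principle]\label{thm:main}
Let $\beta>0$ and $\max(0,d-2)\le s<d$. Assume that $\lambda=0$, or that $\lambda>0$ and $d\le3$. Then $\F$ attains a finite minimum on $\Ps$. A law $P\in\Ps$ is a minimizer if and only if it is a Gibbs state.
\end{theorem}

Finite entropy is not assumed of a Gibbs state; it is part of the conclusion. The theorem also shows that uniqueness of the stationary Gibbs state and uniqueness of the minimizer are the same question.

\begin{corollary}
Under the same assumptions, the Gibbs states form a nonempty compact convex subset of $\Ps$. For fixed $\lambda$ and all but countably many $\beta$, they all have the same energy and the same entropy.
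\end{corollary}

\begin{proof}
The first claim follows from Theorem \ref{thm:main} and Proposition \ref{prop:exist}, as $\F$ is affine. The function $\beta\mapsto\min\F$ is concave, and $W(P)$ is a supergradient at $\beta$ whenever $P$ is a minimizer. A concave function is differentiable outside a countable set.
\end{proof}

\subsection{Summary of contributions}
As in the classical proof \cite{LR,Geo}, we show that a Gibbs state is optimal by exchanging its particles in a large region for those of a competitor. Screening, which makes such an exchange cheap, was developed in \cite{SS,PS,LS} and extended to loops in \cite{HJJ}. Here the exterior is given and cannot be modified, and the following points need new arguments.
\begin{itemize}
\item A flat boundary can expose a whole plane of a crystal and shift the energy at volume order, as in \cite{LL}. We cut along a sphere and interpolate between the two states by random selection in a thin shell.
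\item On a strip, the loops that cross a boundary can be regularized at negligible cost. In higher dimensions they form a time-dependent surface charge. Finite free energy gives its density a moment of order $4/3$. This is exactly the exponent required by the trace inequality in dimension three.
\item The mean of this surface charge cannot be discarded. It costs the square of the difference between the polarizations of the two states. We show that Gibbs states have no polarization by comparing them with shifted copies of themselves.
\end{itemize}

\section{Top-level proof of the main result}\label{sec:top}

We proceed in three steps. We first show that minimizers exist, then that they are Gibbs states, and finally that Gibbs states are minimizers.

\subsection{Lower semicontinuity}

\begin{proposition}[Existence of minimizers]\label{prop:exist}
The free energy has compact sublevel sets and a finite minimum. If $P$ is tempered, then almost all its ergodic components are tempered, and $\F(P)$ is the average of their free energies. In particular, there is an ergodic minimizer.
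\end{proposition}

\begin{proof}
Each $V_r$ is an increasing limit of means of bounded local functions. Hence $W=\sup_rW_r$ is lower semicontinuous and bounded below, and (E2) gives compactness.

To find a state of finite free energy, take a uniformly shifted unit grid. In each cell, independently, place one loop with the normalized law $\M$ restricted to roots in that cell. The entropy is finite. Each time slice has pair correlation at most one, so $V_1<\infty$. Each time slice is also a lattice with independent displacements of bounded variance, so $S_t(\dd k)\le C|k|^2\dd k$ on $B_1$. Thus $W<\infty$.

If $P$ is tempered, then $S_t(\{0\})=0$ for almost every $t$. So almost all ergodic components have intensity one. The averaging property follows from (E3) and monotone convergence.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main} -- minimizers are Gibbs states}
Let $\F(P)<\infty$ and fix a window $\La=\La_L$. Since $n\le\om_t(B_L)$, the variable $n$ is square integrable. By Lemma \ref{lem:U}, $\sup_\xi|H-H^1|$ is then integrable. Next, $H^1(\om_\La|\om)$ is integrable because $V_1(P)<\infty$. Finally, $H^1$ is integrable under $P\otimes\M_\La^{\otimes n}$, because $b(t)$ has a bounded density under $\M_\La$.

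For $\ell>2L+1$, let $\G^\ell\subset\G$ be generated by $n$ and the loops of $\om\setminus\La$ rooted in $[-\ell/2,\ell/2)^d$. For a random law $K$ of $n$ loops in $\La$, put $I(K):=\E\,\Ent(K|\M_\La^{\otimes n})$. Let $I^\ell$ and $I$ be the values of this quantity at the conditional laws of $\om_\La$ given $\G^\ell$ and $\G$. Then $I^\ell<\infty$, and $I^\ell\uparrow I$ by martingale convergence. We call $K$ \emph{bounded} if its density with respect to $\M_\La^{\otimes n}$ is bounded by a constant.

\begin{lemma}[Sparse resampling]\label{lem:sparse}
Let $K$ be bounded and $\G^\ell$-measurable. There are laws $P_\e\in\Ps$, $0<\e<1$, with
\[
\ent(P_\e)\le\ent(P)+\e\ell^{-d}(I(K)-I^\ell),\qquad
W(P_\e)=W(P)+\e\ell^{-d}\,\E\!\int\!\Delta\,\dd K+O(\e^2).
\]
\end{lemma}

Before proving the lemma, we deduce the first half of the theorem.

\begin{proof}[Proof that a minimizer $P$ is a Gibbs state]
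Letting $\e\to0$ in Lemma \ref{lem:sparse} gives
\begin{equation}\label{eq:first}
\beta\,\E\!\int\!H\,\dd K+I(K)\ge\beta\,\E H(\om_\La|\om)+I^\ell .
\end{equation}
Now let $K$ be bounded and $\G$-measurable, and apply \eqref{eq:first} to $\E[K|\G^\ell]$. Conditioning lowers $I(K)$ by convexity. The energy term converges as $\ell\to\infty$ by dominated convergence. So \eqref{eq:first} holds for $K$, with $I$ in place of $I^\ell$.

The density of $G(\cdot|\om)$ is bounded for almost every $\om$. Take $K=G$ on the event that this density is at most $j$, and $K=\M_\La^{\otimes n}$ otherwise. As $j\to\infty$, the left side of \eqref{eq:first} tends to $-\E\log Z$. Here $\log Z$ is integrable, since it lies between $-\beta\int H\,\dd\M_\La^{\otimes n}$ and $-\beta\inf H$. Thus
\[
0\ge I+\beta\,\E H(\om_\La|\om)+\E\log Z=\E\,\Ent\big(\mathrm{Law}(\om_\La|\G)\,\big|\,G\big).
\]
Hence the two conditional laws agree.
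\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:sparse}]
Take a uniformly shifted copy of $\ell\Z^d$. At each site $x$, draw a new content for the window $\La+x$ from the translate of $K$. These draws are independent given $\om$. Declare each site active with probability $\e$, independently, and use the new content at the active sites only. Let $P_\e$ be the resulting law.

\emph{Entropy.} Fix the shift and the active sites, and consider the loops rooted in a large cube that is a union of cells. Apply the chain rule, conditioning on the numbers of loops in the active windows and on all other loops in the cube. The law of these data does not change. Under $\Pi$ the active windows are conditionally independent. So before resampling the conditional relative entropy is at least the sum over the windows, and each term is at least $I^\ell$. After resampling each active window contributes exactly $I(K)$. Convexity in the shift and the active sites gives the first claim.

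\emph{Energy.} Different windows do not interact through $v_1$. Therefore
\[
V_1(P_\e)-V_1(P)=\e\ell^{-d}\,\E\!\int\!\big(H^1(\xi|\om)-H^1(\om_\La|\om)\big)K(\dd\xi).
\]
Let $\mu_{x,t}$ be the change of charge proposed at site $x$, and let $S'_t$ be the spectral measure of $\sum_x\mu_{x,t}$, summed over all sites. Let $S^\e_t$ be the spectral measure of the net charge under $P_\e$. For $f=u_1-u_{r'}$, averaging over the active sites gives
\[
\int\hat f\,\dd S_t^\e-\int\hat f\,\dd S_t=\frac{2\e}{\ell^{d}}\E\langle\mu_t,f*\nu_t\rangle+\frac{\e(1-\e)}{\ell^{d}}\E\langle\mu_t,f*\mu_t\rangle+\e^2\int\hat f\,\dd S'_t ,
\]
where $\mu_t$ is the change proposed in $\La$. Join the old and new positions in each window by segments, using a uniformly random pairing. This writes $\sum_x\mu_{x,t}$ as the divergence of a stationary vector measure whose local second moments are at most $C\,\E n^2$. Since $\alpha\le2$, the function $|k|^2\hat u_1(k)$ is bounded and decays rapidly. So the last integral is bounded uniformly in $r'$ and $t$. Integrate over $t$, let $r'\to\infty$ using Lemma \ref{lem:U}, and compare with \eqref{eq:Delta}.
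\end{proof}

\subsection{Proof of Theorem \ref{thm:main} -- Gibbs states are minimizers}
The \emph{polarization} of a tempered law $P$ is the continuous function
\[
\pi_P(t):=\E_P\sum_\square\big(b(t)-b(0)\big).
\]
It vanishes at $t=0$ and $t=1$, and it vanishes identically if $\lambda=0$. The next result is the core of the paper.

\begin{proposition}[Comparison of free energies]\label{prop:comp}
Under the assumptions of Theorem \ref{thm:main}, let $P$ be an ergodic Gibbs state, and let $Q\in\Ps$ be ergodic with $\F(Q)<\infty$. Then
\[
\F(P)\le\F(Q)+C\beta\int_0^1|\pi_P(t)-\pi_Q(t)|^2\dd t,
\]
where $C$ does not depend on $P$ or $Q$.
\end{proposition}

We first show how it completes the proof.

\begin{proof}[Proof that a Gibbs state $P$ is a minimizer]
We may assume that $P$ is ergodic. Indeed, an invariant event agrees almost surely with an event determined by the loops rooted outside any given bounded set \cite[Proposition 14.9]{Geo}. So conditioning on the invariant $\sigma$-algebra does not change the law of $\om_\La$ given $\G$. Along a subsequence the limit in Lemma \ref{lem:U} holds almost surely, so $H$ is also unchanged. Thus almost all ergodic components are Gibbs states, and Proposition \ref{prop:exist} applies.

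Let $Q$ be an ergodic minimizer. Proposition \ref{prop:comp} gives $\F(P)<\infty$, and it finishes the proof if $\pi_P=\pi_Q=0$. Since $Q$ is itself a Gibbs state, it suffices to prove $\pi_P=0$ when $\lambda>0$.

Let $h\in C^2([0,1];\R^d)$ vanish at $0$ and $1$, and let $P^h$ be obtained by adding $h$ to every loop. Each time slice is only translated, so $W(P^h)=W(P)$. Moreover, $P^h$ is ergodic and $\pi_{P^h}=\pi_P+h$. The Cameron--Martin formula gives
\[
\ent(P^h)=\ent(P)+\lambda^{-2}\int_0^1\Big(\tfrac12|\dot h|^2-\ddot h\cdot\pi_P\Big)\dd t .
\]
Apply Proposition \ref{prop:comp} to the pair $P$, $P^{\e h}$. This yields $\e\int\ddot h\cdot\pi_P\le O(\e^2)$ for both signs of $\e$. Hence $\int\ddot h\cdot\pi_P=0$ for all $h$. So $\pi_P$ is affine, and therefore zero.
\end{proof}

\section{Entropy and energy estimates}\label{sec:est}

This section collects the bounds needed for screening. Constants $C$ do not depend on the scales $r$, $R$ and $w$ used below.

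\subsection{Entropy bounds: long loops}
The first part of the next lemma is the entropy argument of \cite[Section 3.1]{HJJ}, which goes back to \cite{GZ}. We apply it to $\psi$ rather than to the range, because we also need to count loops that arrive from far away.

\begin{lemma}[Bound on long loops]\label{lem:range}
If $\ent(P)<\infty$, then $\E_P\sum_\square\psi^2<\infty$. If $P$ is tempered and $1\le w\le R$, then
\[
\E_P\#\{b\in\om:\ \psi(b)>w,\ b\text{ meets }B_R\}\le CR^dw^{-2}\tau_P(w),\qquad\tau_P(w):=\E_P\sum_\square\psi^2\one\{\psi>w\}.
\]
\end{lemma}

\begin{proof}
The function $\psi$ is finite and satisfies $\psi(b+h)\le\psi(b)+\|\dot h\|_{L^2}$. By Gaussian concentration \cite{Bor}, $e^{a\psi^2}$ has a finite mean $A$ under the bridge law for some $a>0$. The entropy inequality and the Laplace functional of $\Pi$ give $a\,\E_P\sum_\square\psi^2\le\ent(P)+A-1$.

The translates of $b$ that meet $B_R$ correspond to a set of shifts of volume at most $CR^{d-1}(R+\psi(b))$. If $\psi(b)>w$, this is at most $CR^d\psi(b)^2/w^2$. Stationarity gives the second claim.
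\end{proof}

\subsection{Energy bounds at large scales}
For tempered $P$, set
\[
\epsilon_t(r):=\int|k|^{-\alpha}\langle rk\rangle^{-d-3}\,\dd S_t(k).
\]
By \eqref{eq:uhat}, \eqref{eq:W} and the uniform bound on $S_t$, the function $\epsilon_t(1)$ is integrable in $t$. Dominated convergence gives
\begin{equation}\label{eq:eps}
\lim_{r\to\infty}\int_0^1\epsilon_t(r)\,\dd t=0 .
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:U}]
The background does not contribute to differences of the potential, so we may replace $\om_t$ by $\nu_t$. Let $r'<r''$. A derivative of order $j\ge1$ of $(u_{r'}-u_{r''})*\nu_t$ has second moment at most $\int|k|^{2j}\hat u_{r'}^2\,\dd S_t$. This is at most $C_j\epsilon_t(r')$ because $\alpha\le2$. Now use \eqref{eq:eps} and Sobolev embedding.
\end{proof}

For the planar Coulomb gas, this spectral construction of the field appears in \cite{SWY}.

Let $2\le r\le R$. We measure charges and potentials by the dual norms
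\[
\|\mu\|_-^2:=\int m|\hat\mu|^2,\qquad\|f\|_+^2:=\int\frac{|\hat f|^2}{m},\qquad m(k):=(|k|+R^{-1})^{-\alpha}\langle rk\rangle^{-d-3}.
\]
Fix $\varphi\in C_c^\infty$ with $\varphi=1$ on $B_2$, and put $\varphi_R:=\varphi(\cdot/R)$. Since $m(p)/m(k)\le\langle R(k-p)\rangle^{d+5}$, we have
\begin{equation}\label{eq:wave}
\|\varphi_Re^{ip\cdot x}\|_+^2\le CR^d/m(p).
\end{equation}
For a function $f$ and a signed measure $\mu$ on $B_{2R}$ we record that
\begin{equation}\label{eq:basic}
\|f\|_-^2\le CR^\alpha\|f\|_{L^2}^2,\qquad|\mu(B_{2R})|^2\le CR^s\|\mu\|_-^2,\qquad
\|\delta_x\|_-^2\le\begin{cases}C,&s>0,\\ C\log R,&s=0.\end{cases}
\end{equation}
The second bound is \eqref{eq:wave} at $p=0$.

\begin{lemma}[Long-range cost of a move]\label{lem:move}
Let $P$ be tempered. There are random variables $\Theta_t$ with $\E\Theta_t^2\le CR^d\epsilon_t(r)$ such that, for all neutral $\mu$ on $B_{2R}$,
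\[
\langle\mu,U_{r,t}\rangle+\tfrac12\langle\mu,u_r*\mu\rangle\le C\|\mu\|_-^2+\Theta_t^2 .
\]
\end{lemma}

\begin{proof}
Put $f_p(x):=\varphi_R(x)(e^{ip\cdot x}-e^{-R^2|p|^2})$. We claim that
\begin{equation}\label{eq:fp}
\|f_p\|_+^2\le CR^d\min(1,R|p|)^2/m(p).
\end{equation}
For $R|p|\ge1$ this follows from \eqref{eq:wave}. For $R|p|\le1$, the function $f_p(R\,\cdot)/(R|p|)$ stays in a bounded subset of $C_c^\infty$, and $m(p)$ is comparable to $R^\alpha$. This proves the claim.

Let $\Theta_t:=\inf_{c\in\R}\|\varphi_R(U_{r,t}-c)\|_+$. By neutrality, $|\langle\mu,U_{r,t}\rangle|\le C\|\mu\|_-\Theta_t$. Approximate $U_{r,t}$ by $(u_r-u_{r'})*\nu_t$, and take for $c$ the Gaussian average of the latter at scale $R$. The definition of $S_t$ and Fatou's lemma give
\[
\E\Theta_t^2\le\int\|f_p\|_+^2\,\hat u_r(p)^2\,\dd S_t(p)\le CR^d\epsilon_t(r).
\]
The last step uses \eqref{eq:uhat}, \eqref{eq:fp} and $\alpha\le2$.

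For the quadratic term, $\hat u_r\le Cm$ on $\{|k|\ge1/R\}$. If $|k|\le1/R$, then $\hat\mu(k)=\langle\mu,f_{-k}\rangle$, and so $|\hat\mu(k)|^2\le CR^{d+2-\alpha}|k|^2\|\mu\|_-^2$. Integrating against $|k|^{-\alpha}$ over $B_{1/R}$ gives $C\|\mu\|_-^2$.
\end{proof}

Fix a smooth probability density $\eta$ supported in $B_1$, and write $\eta_w:=w^{-d}\eta(\cdot/w)$. For $1\le w\le R/10$ define the cutoff and the shell
\[
\chi:=\one_{B_{R-w}}*\eta_w,\qquad A:=B_{R+2w}\setminus B_{R-4w}.
\]
Thus $\chi=1$ on $B_{R-2w}$, $\chi=0$ outside $B_R$, and $|\nabla^j\chi|\le C_jw^{-j}$.

\begin{lemma}[Cutting along a sphere]\label{lem:sphere}
If $P$ is tempered, then for any choice of $w=w(R)$,
\[
\limsup_{R\to\infty}R^{-d}\int_0^1\E\|\chi\nu_t\|_-^2\,\dd t\le C\int_0^1\epsilon_t(r)\,\dd t .
\]
\end{lemma}

\begin{proof}
The decay of the Fourier transform of a ball gives $|\hat\chi(k)|^2\le CR^{2d}\langle Rk\rangle^{-d-1}$, uniformly in $w$. We have
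\[
\E\|\chi\nu_t\|_-^2=\iint m(k)|\hat\chi(k-p)|^2\,\dd k\,\dd S_t(p).
\]
The region $|k|\ge|p|/2$ contributes at most $CR^dm(p)$ to the inner integral, and hence at most $CR^d\epsilon_t(r)$ in total. For the other region, note that
\[
\int_{|k|<|p|/2}m\le CR^{-s}\min(\langle Rp\rangle,R)^{s+1/2}.
\]
After division by $R^d$, its contribution to the inner integral is therefore at most
\[
CR^\alpha\langle Rp\rangle^{-\alpha-1/2}\quad(|p|\le1),\qquad CR^{-1/2}|p|^{-d-1}\quad(|p|>1).
\]
These bounds tend to zero for $p\ne0$. They are dominated by $C|p|^{-\alpha}$ and $C|p|^{-d-1}$, which are integrable against $\dd S_t\,\dd t$ on the respective regions.
\end{proof}

The last estimate is needed only for $\lambda>0$. For a signed measure $\sigma$ put $\|\sigma\|_p:=(\sum_c|\sigma|(c)^p)^{1/p}$, where $c$ runs over the unit lattice cubes.

\begin{lemma}[Energy of a surface charge]\label{lem:surface}
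Let $d\le3$, and let $\sigma$ be supported in $D$, where $D=A$ or $D=B_R$. Then
\[
\|\sigma\|_-\le CR^{1-d/2}|D|^{1/4}\|\sigma\|_{4/3},\qquad\|\partial_i\sigma\|_-\le C\|\sigma\|_{4/3}.
\]
\end{lemma}

\begin{proof}
We test against $\Psi$ with $\|\Psi\|_+\le1$. Note that $1/m\ge c(|k|^2+R^{-2})\langle k\rangle^{d+1}$. Sobolev embedding on unit cubes gives
\[
\sum_c\sup_c\big(|\nabla\Psi|^2+R^{-2}|\Psi|^2\big)\le C .
\]
Since $\|\sigma\|_2\le\|\sigma\|_{4/3}$, this proves the second bound. It also shows that $\Psi^*(x):=\sup_{|y-x|\le\sqrt d}|\Psi(y)|$ satisfies $\int(|\nabla\Psi^*|^2+R^{-2}|\Psi^*|^2)\le C$.

For $d\le3$, the space $H^1(\R^d)$ embeds in $L^4(\R^d)$, and it has traces in $L^4$ of the unit sphere. By scaling, the mean of $|\Psi^*|^4$ over $B_{2R}$, and over each sphere with radius in $[R/2,2R]$, is at most $CR^{4-2d}$. Hence $\sum_{c\cap D\ne\emptyset}\sup_c|\Psi|^4\le CR^{4-2d}|D|$. H\"older's inequality gives the first bound.
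\end{proof}

\section{Screening}\label{sec:screen}

Let $P$ and $Q$ be as in Proposition \ref{prop:comp}, and let $\om\sim P$ and $\tilde\om\sim Q$ be independent. We will remove the loops of $\om$ in a large ball and insert those of $\tilde\om$. The aim is that the change of charge creates almost no field at large scales.

A family of random variables $X_{r,R}\ge0$ is called \emph{negligible} if
\[
\lim_{r\to\infty}\limsup_{R\to\infty}\mathbb P(X_{r,R}>\e R^d)=0\qquad\text{for every }\e>0 .
\]
Finite sums of negligible families are negligible. We write $o_{\mathbb P}$ for bounds in probability as $R\to\infty$ at fixed $r$.

\subsection{Choice of the shell}
Put $w:=\delta R$, where $\delta=\delta(R)\to0$ is chosen as follows. If $s=0$, let $\delta:=(\log R)^{-2}$. If $s>0$, let $\delta\to0$ so slowly that
\begin{equation}\label{eq:delta}
w\to\infty,\qquad\delta^{-2}\big(\tau_P(w)+\tau_Q(w)\big)\to0 .
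\end{equation}
This is possible because $\tau_P$ and $\tau_Q$ vanish at infinity. A loop is \emph{short} if $\psi(b)\le w$, and \emph{long} otherwise. Set
\[
\theta(b):=\chi(b(0))\,\one\{b\text{ is short}\}.
\]
Every loop with $\theta(b)>0$ is contained in $B_{2R}$. Select each loop of $\om$ and of $\tilde\om$ independently with probability $\theta(b)$. Call the selected collections $\om'$ and $\tilde\om'$, and their sizes $n'$ and $\tilde n'$. By the ergodic theorem, $n'/|B_R|$ and $\tilde n'/|B_R|$ tend to one in probability.

\subsection{Charge of the selected loops}
At large scales, the selected charge depends on the state only through its polarization.

\begin{proposition}[Profile of the selected charge]\label{prop:profile}
We have
\[
\om'_t=\chi-\pi_P(t)\cdot\nabla\chi+\zeta_t,
\]
where $\int_0^1\|\zeta_t\|_-^2\dd t$ is negligible. The same holds for $\tilde\om'$, with $\pi_Q$ and a remainder $\tilde\zeta_t$.
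\end{proposition}

\begin{proof}
The proof uses only that $P$ is ergodic and tempered. Write $\om'_t=\chi+\chi\nu_t+\sigma_t+e_t^{\rm l}+e_t^{\rm s}$, where
\begin{gather*}
\sigma_t:=\sum_{b\in\om}\big(\one\{b\in\om'\}-\theta(b)\big)\delta_{b(t)},\qquad
e_t^{\rm l}:=-\sum_{b\text{ long}}\chi(b(t))\delta_{b(t)},\\
e_t^{\rm s}:=\sum_{b\text{ short}}\big(\chi(b(0))-\chi(b(t))\big)\delta_{b(t)} .
\end{gather*}

\medskip\noindent\textbf{Step 1: Cutoff and selection noise.}
The term $\chi\nu_t$ is negligible by Lemma \ref{lem:sphere} and \eqref{eq:eps}. Given $\om$, the summands of $\sigma_t$ are independent and centered, and only loops rooted in $A$ contribute. Hence $\E\|\sigma_t\|_-^2\le|A|\,\|\delta_0\|_-^2$. This is $o(R^d)$ by \eqref{eq:basic} and the choice of $\delta$.

If $\lambda=0$, the remaining terms vanish. From now on $\lambda>0$ and $d\le3$. For $D\in\{A,B_R\}$ put $X_t^D:=|D|^{-1}\sum_{c\cap D\ne\emptyset}\om_t(c)^2$. Then $\int_0^1\E X_t^D\dd t$ is bounded in $R$. For weights $a(b)\ge0$, the Cauchy--Schwarz and H\"older inequalities give
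\begin{equation}\label{eq:holder}
\Big\|\sum_{b(t)\in D}a(b)\delta_{b(t)}\Big\|_{4/3}\le\big(|D|X_t^D\big)^{1/4}\Big(\sum_{b(t)\in D}a(b)^2\Big)^{1/2}.
\end{equation}

\medskip\noindent\textbf{Step 2: Long loops.}
Let $N$ be the number of long loops that meet $B_R$. By Lemma \ref{lem:range}, $\E N\le CR^{d-2}\delta^{-2}\tau_P(w)$.

If $s>0$, then Lemma \ref{lem:surface} and \eqref{eq:holder} give $\|e^{\rm l}_t\|_-^2\le CR^2N(X_t^{B_R})^{1/2}$. The time integral is $o_{\mathbb P}(R^d)$ by \eqref{eq:delta}. If $s=0$, then $d\le2$ and $\E N\le C(\log R)^4$. In this case the bound $\|e_t^{\rm l}\|_-^2\le CN^2\log R$ suffices.

\medskip\noindent\textbf{Step 3: Short loops at a fixed time.}
Fix $t$ with $\E\,\om_t(\square)^2<\infty$. We show that
\[
Z_t:=R^{-d}\|e_t^{\rm s}+\pi_P(t)\cdot\nabla\chi\|_-^2
\]
tends to zero in probability. For a stationary random measure $\mathsf j$, let $[\mathsf j]$ be the $L^{4/3}(P)$-norm of $|\mathsf j|(\square)$. Since $|A|\le CR^{d-1}w$, Lemma \ref{lem:surface} shows that
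\begin{equation}\label{eq:layer}
|\sigma|\le w^{-1}\one_A|\mathsf j|\quad\Longrightarrow\quad\big(\E\|\sigma\|_-^{4/3}\big)^{3/4}\le CR^{d/2}[\mathsf j].
\end{equation}
As in \eqref{eq:holder}, we have $[\sum_b\psi(b)\delta_{b(t)}]<\infty$. So the current
\[
\mathsf J:=\sum_{b\in\om}\big(b(t)-b(0)\big)\delta_{b(t)}
\]
satisfies $[\mathsf J]<\infty$. Its mean density is $\pi_P(t)$. By Taylor's formula,
\[
|e_t^{\rm s}+\nabla\chi\cdot\mathsf J|\le Cw^{-1}\one_A\sum_{b\in\om}\psi(b)\min\big(1,\psi(b)/w\big)\delta_{b(t)} .
\]
By \eqref{eq:layer} and dominated convergence, $\|e_t^{\rm s}+\nabla\chi\cdot\mathsf J\|_-=o_{\mathbb P}(R^{d/2})$.

It remains to replace $\mathsf J$ by its mean. For $\rho\ge1$ put $\mathsf J_\rho:=\eta_\rho*\eta*\mathsf J$. The mean ergodic theorem gives $[\mathsf J_\rho-\pi_P(t)]\to0$ as $\rho\to\infty$. By \eqref{eq:layer}, the term $\nabla\chi\cdot(\mathsf J_\rho-\pi_P(t))$ is thus as small as we wish, uniformly in $R$.

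Finally, fix $\rho$. The measure $\delta_0-\eta_\rho*\eta$ is the divergence of a finite vector measure with compact support. So $\mathsf J-\mathsf J_\rho=\sum_i\partial_i\mathsf K_i$ with stationary $\mathsf K_i$ and $[\mathsf K_i]<\infty$. Write
\[
\nabla\chi\cdot\partial_i\mathsf K_i=\partial_i(\nabla\chi\cdot\mathsf K_i)-(\partial_i\nabla\chi)\cdot\mathsf K_i .
\]
We bound the $L^{4/3}(P)$-norms of $\|\cdot\|_-$ for the two terms. By Lemma \ref{lem:surface}, the first is at most $Cw^{-1}|A|^{3/4}[\mathsf K_i]\le CR^{3(d-1)/4}w^{-1/4}[\mathsf K_i]$. By \eqref{eq:layer}, the second is at most $Cw^{-1}R^{d/2}[\mathsf K_i]$. Both are $o(R^{d/2})$, because $d\le3$ and $w\to\infty$.

\medskip\noindent\textbf{Step 4: Integration over time.}
Let $Y$ be $|A|^{-1}$ times the sum of $\psi^2$ over the loops rooted within distance $2w$ of $A$. Then $\E Y$ is bounded in $R$. We have $|e_t^{\rm s}|\le Cw^{-1}\one_A\sum_{b\text{ short}}\psi(b)\delta_{b(t)}$, and $\pi_P$ is bounded. Lemma \ref{lem:surface} and \eqref{eq:holder} therefore give
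\[
Z_t\le C_P(1+Y)\big(1+(X_t^A)^{1/2}\big).
\]
So $Z_t/(1+Y)$ is bounded in $L^2(P\otimes\dd t)$. By Step 3 it tends to zero in measure, and hence in $L^1$. Since $Y$ is tight, $\int_0^1Z_t\,\dd t\to0$ in probability.
\end{proof}

\subsection{Construction of the screened configuration}
The DLR equations require us to keep the number of loops fixed. Let $\M_\theta$ be the probability measure proportional to $\theta\M$, and put $q:=n'-\tilde n'$. If $q\ge0$, add $q$ independent loops with law $\M_\theta$ to $\tilde\om'$. If $q<0$, delete a uniformly chosen set of $|q|$ loops from $\tilde\om'$. Call the result $\xi'$.

The screened configuration is $(\om\setminus\om')\cup\xi'$. It differs from $\om$ only in the window $\La_{2R}$, where it has the same number of loops. Let $\Delta$ be the cost \eqref{eq:Delta} of this replacement, so that $\mu_t=\xi'_t-\om'_t$.

\subsection{Energy change due to screening}

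\begin{proposition}[Cost of the replacement]\label{prop:cost}
There is a constant $C$, independent of $P$ and $Q$, such that for every
\begin{equation}\label{eq:gamma}
\gamma>W(Q)-W(P)+C\int_0^1|\pi_P-\pi_Q|^2\dd t
\end{equation}
we have $\mathbb P(\Delta\le\gamma|B_R|)\to1$ as $R\to\infty$.
\end{proposition}

\begin{proof}
We treat the two parts of \eqref{eq:Delta} separately.

\medskip\noindent\emph{Scales above $r$.}
Since $\int\nabla\chi=0$, Proposition \ref{prop:profile} gives $q=(\zeta_t-\tilde\zeta_t)(B_{2R})$ for every $t$. By \eqref{eq:basic}, $q^2R^{-s}$ is negligible. Hence so is $|q|\log R$, as $s<d$.

Let $\kappa_t:=\xi'_t-\tilde\om'_t$, and let $\bar\kappa_t$ be its conditional mean given $\om'$ and $\tilde\om'$. Sampling without replacement has no larger variance than sampling with replacement. So in both cases the conditional mean of $\|\kappa_t-\bar\kappa_t\|_-^2$ is at most $C|q|\log R$.

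Under $\M_\theta$, the position $b(t)$ has density at most $CR^{-d}$. If $q\ge0$, then \eqref{eq:basic} gives $\|\bar\kappa_t\|_-^2\le Cq^2R^{-s}$. If $q<0$, then $\bar\kappa_t=(q/\tilde n')\tilde\om'_t$, and
\[
\|\bar\kappa_t\|_-^2\le2(q/\tilde n')^2\big(CR^{2d-s}+\|\tilde\om'_t-\chi\|_-^2\big).
\]
For $\lambda>0$, Lemma \ref{lem:surface} gives $\|\nabla\chi\|_-^2\le CR^d$. Also $\tilde n'/|B_R|\to1$ and $q/\tilde n'\to0$ in probability. Together with Proposition \ref{prop:profile}, these facts show that $\int_0^1\|\kappa_t\|_-^2\dd t$ is negligible. Now
\[
\mu_t=(\pi_P(t)-\pi_Q(t))\cdot\nabla\chi+\tilde\zeta_t-\zeta_t+\kappa_t .
\]
By Lemma \ref{lem:move} and \eqref{eq:eps}, the time integral in \eqref{eq:Delta} is at most $C|B_R|\int_0^1|\pi_P-\pi_Q|^2\dd t$ plus a negligible term.

\medskip\noindent\emph{Scales below $r$.}
Fix $r$, and recall that $v_r\ge0$. The removed energy is at least the $v_r$-energy of the pairs within $\om'$. Restrict to pairs with $\psi\le j$ that are rooted well inside $B_{R-2w}$. The ergodic theorem, followed by $j\to\infty$, bounds this energy from below by $|B_R|V_r(P)-o_{\mathbb P}(R^d)$.

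The inserted energy has three parts. First, the pairs within $\tilde\om'$ contribute at most $|B_R|V_r(Q)+o_{\mathbb P}(R^d)$, again by the ergodic theorem.

Second, $\tilde\om'_t$ has intensity at most one and is independent of $\om\setminus\om'$. Their mean interaction is thus at most $\int v_r$ times the mean of $(\om\setminus\om')_t(B_{R+2w+r})$. An unselected loop is either long or stays outside $B_{R-4w}$, so this mean is $o(R^d)$.

Third, the added loops have conditional mean energy at most
\[
C_rR^{-d}|q|\int_0^1\big(n'+\om_t(B_{3R})\big)\dd t=o_{\mathbb P}(R^d).
\]

Altogether, the first part of \eqref{eq:Delta} is at most $|B_R|(W_r(Q)-W_r(P))+o_{\mathbb P}(R^d)$. Let $R\to\infty$ and then $r\to\infty$.
\end{proof}

\section{Comparison of free energies}\label{sec:comp}

We keep the notation of Section \ref{sec:screen}. The DLR equation in $\La_{2R}$ and the independence of the selections determine the law of $\om'$ given $n'$ and $\om\setminus\om'$. Its density $p$ with respect to $\M_\theta^{\otimes n'}$ is proportional to the Boltzmann factor of the whole window. Dividing by its value at $\om'$, we obtain
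\begin{equation}\label{eq:dlr}
\frac1{p(\om')}=\int e^{-\beta\Delta(\xi')}\,\M_\theta^{\otimes n'}(\dd\xi').
\end{equation}
Here $\Delta(\xi')$ is the cost of replacing $\om'$ by $\xi'$. We bound the left side using the entropy of $P$, and the right side using the screened configurations.

\begin{proof}[Proof of Proposition \ref{prop:comp}]\

\medskip\noindent\textbf{Step 1: Entropy of the removed loops.}
Let $h<\ent(P)$. We claim that
\begin{equation}\label{eq:plower}
\mathbb P\big(\log p(\om')\ge h|B_R|\big)\to1 .
\end{equation}
By the variational formula for relative entropy, there are a cube $D$, a number $j$ and a bounded function $f$ with the following properties. The function depends only on the loops rooted in $D$ with $\psi\le j$, and
\[
\E_\Pi e^f=1,\qquad\E_Pf>h|D|.
\]
Let $f_x$ be its translate to $D+x$. Put $F:=|D|^{-1}\int f_x\,\dd x$, where the integral is over all $x$ with $D+x\subset B_{R-2w}$. Once $w\ge j$, all loops on which $F$ depends have $\theta=1$, so $F(\om')=F(\om)$. By the ergodic theorem, $F/|B_R|\to\E_Pf/|D|$ in probability.

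Let $\Pi_\theta$ be the Poisson process with intensity $\theta\M$. The function $F$ is an average, over the shifts of a grid, of sums over disjoint cubes. So $\E_{\Pi_\theta}e^F\le1$ by Jensen's inequality. Hence
\[
\E\Big[\frac{e^{F(\om')}}{p(\om')}\,\Big|\,n',\om\setminus\om'\Big]\le\int e^F\dd\M_\theta^{\otimes n'}\le\frac1{\Pi_\theta(\#=n')}.
\]
Both $n'$ and the mean number of loops under $\Pi_\theta$ are asymptotic to $|B_R|$. By Stirling's formula, $\log\Pi_\theta(\#=n')=o_{\mathbb P}(R^d)$. Markov's inequality now gives \eqref{eq:plower}.

\medskip\noindent\textbf{Step 2: Entropy of the inserted loops.}
Given $\om$ and $\om'$, the law $K_{n'}$ of $\xi'$ depends only on $n'$. It is the image of $Q_{B_R}$ under a Markov kernel: select with probability $\theta$, and then adjust the number of loops to $n'$. The same kernel maps $\Pi_{B_R}$ to $\M_\theta^{\otimes n'}$. By the data processing inequality and (E1),
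\begin{equation}\label{eq:Kent}
\Ent\big(K_{n'}\big|\M_\theta^{\otimes n'}\big)\le\Ent(Q_{B_R}|\Pi_{B_R})\le|B_R|\,\ent(Q)+o(R^d),
\end{equation}
uniformly in $n'$.

\medskip\noindent\textbf{Step 3: Conclusion.}
Fix $\gamma$ as in \eqref{eq:gamma} and $\e\in(0,1)$. By Proposition \ref{prop:cost} and \eqref{eq:plower}, for large $R$ there is a pair $(\om,\om')$ that satisfies \eqref{eq:dlr} and
\[
\log p(\om')\ge h|B_R|,\qquad K_{n'}(\Delta\le\gamma|B_R|)\ge1-\e .
\]
For any probability measures $K,K'$ and any event $E$, one has $\Ent(K|K')\ge-K(E)\log K'(E)-\log2$. With \eqref{eq:Kent}, this gives
\[
\log\M_\theta^{\otimes n'}(\Delta\le\gamma|B_R|)\ge-\frac{|B_R|\,\ent(Q)}{1-\e}-o(R^d).
\]
Restrict the integral in \eqref{eq:dlr} to this event, take logarithms and let $R\to\infty$. We obtain
\[
h\le\beta\gamma+\frac{\ent(Q)}{1-\e}.
\]
Finally, let $\e\downarrow0$ and $h\uparrow\ent(P)$, and let $\gamma$ decrease to the right side of \eqref{eq:gamma}.
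\end{proof}

\appendix
\section{Energy in terms of electric field}\label{app:field}

This appendix is not used in the proofs above. It compares our conventions with those of earlier work.

\subsection*{The specific energy}
Let $\lambda=0$. We recall the electric energy of \cite{PS,LS} in the stationary form of \cite{Leb16}. If $\alpha=2$, one works in $\R^d$. Otherwise one adds a coordinate $y$ and the weight $|y|^{1-\alpha}$. Then $g$ is $c$ times the fundamental solution of the weighted Laplacian, for some $c>0$.

Consider stationary fields $E$ whose weighted divergence is $-c\nu$. Let $E_a$ be obtained by spreading each charge over a sphere of radius $a$, so that its potential becomes $\min(g,g(a))$. The electric energy is the infimum over $E$ of $\lim_{a\to0}(c^{-1}\mathcal E_a-g(a))$. Here $\mathcal E_a$ is the mean weighted integral of $|E_a|^2$ per unit $d$-dimensional volume. We check that it equals $2W(P)$. Both quantities are infinite unless $\om(\square)$ is square integrable, by the discrepancy bound \cite[Lemma 2.2]{PS}.

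Let $g_a(x)$ be the mutual energy of two spread charges at separation $x$. Then $g_a(0)=g(a)$ and $g_a\le g$, with equality for $|x|\ge2a$. In the spectral decomposition under translations, the divergence constraint separates by frequency. At $k\ne0$ the gradient field has the least energy, namely $c\,\hat g_a(k)$. At $k=0$, finite energy requires $S(\{0\})=0$. In that case the spreading in the $y$-direction leaves a mean source whose energy is $O(a^\alpha)$. The optimal fields for different $a$ come from a single $E$. So the electric energy equals $\lim_{a\to0}(\int\hat g_a\,\dd S-g(a))$.

The function $f_a:=g_a-u_1$ is continuous with compact support. For small $a$ it satisfies $0\le f_a\le v_1$, with $f_a=v_1$ outside $B_{2a}$. Therefore
\[
\int\hat g_a\,\dd S-g(a)=\int\hat u_1\,\dd S-u_1(0)+\E\sum_{x\in\om\cap\square}\ \sum_{x'\ne x}f_a(x-x')-\int f_a\ \longrightarrow\ 2W(P).
\]

\subsection*{The exterior potential}
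The DLR equations are often written by summing the exterior charges and the background with a spatial cutoff. This gives the same Hamiltonian. Indeed, for fixed $x$ consider
\[
\int\big(u_1(x-y)-u_1(y)\big)\varphi(y/L)\,\nu_t(\dd y).
\]
The omitted part of the kernel is a sum of smooth pieces on dyadic scales $\rho\ge L$. Their Fourier transforms are bounded by $C_j\rho^{\alpha-1}\langle\rho k\rangle^{-j}$. Since $\alpha-1\le\alpha/2$, the square of the sum is at most $C|k|^{-\alpha}\langle Lk\rangle^{-d-3}$. So the mean square distance to $U_{1,t}(x)$ is at most $C\epsilon_t(L)$, which tends to zero.

A radial nonincreasing cutoff is an average of indicator functions of balls. Hence summation over growing balls also gives the same result, whenever it converges almost surely.

\section{Notation Guide}

\begin{center}
\begin{tabular}{r|l|l}
Symbol & Object & Where defined\\\hline
$v_r$, $u_r$ & parts of $g$ at scales below and above $r$ & Section \ref{sec:model}\\
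$\om_t$, $\nu_t$, $S_t$ & time slice, net charge, spectral measure & Section \ref{sec:model}\\
$\psi$ & size of a loop & Section \ref{sec:model}\\
$W$, $\F$ & specific energy, free energy & \eqref{eq:W} and below\\
$U_{r,t}$ & long-range potential & Lemma \ref{lem:U}\\
$\Delta$ & cost of a replacement & \eqref{eq:Delta}\\
$\pi_P$ & polarization & Section \ref{sec:top}\\
$\|\cdot\|_\pm$, $\chi$, $A$ & norms, cutoff, shell & Section \ref{sec:est}\\
$\theta$, $\om'$, $\xi'$ & selection probability, removed and inserted loops & Section \ref{sec:screen}
\end{tabular}
\end{center}

\begin{thebibliography}{DHLM21}
\bibitem[Ass26]{Ass} T.~Assiotis, \emph{Uniqueness for DLR equations of $\mathsf{Sine}_\beta$}, arXiv:2609.06832.
\bibitem[Bor75]{Bor} C.~Borell, \emph{The Brunn--Minkowski inequality in Gauss space}, Invent. Math. \textbf{30} (1975).
\bibitem[BM99]{BM} D.~C. Brydges and P.~A. Martin, \emph{Coulomb systems at low density: a review}, J. Stat. Phys. \textbf{96} (1999).
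\bibitem[CL26]{CL} S.~Chabredier and T.~Lebl\'e, \emph{DLR variational principle for the one-dimensional log-gas and another proof of existence of Sine-beta}, arXiv:2611.19271.
\bibitem[DPRZ02]{DPRZ} P.~Dai Pra, S.~Roelly, and H.~Zessin, \emph{A Gibbs variational principle in space-time for infinite-dimensional diffusions}, Probab. Theory Related Fields \textbf{122} (2002).
\bibitem[Der16]{Der} D.~Dereudre, \emph{Variational principle for Gibbs point processes with finite range interaction}, Electron. Commun. Probab. \textbf{21} (2016).
\bibitem[DHLM21]{DHLM} D.~Dereudre, A.~Hardy, T.~Lebl\'e, and M.~Ma\"ida, \emph{DLR equations and rigidity for the Sine-beta process}, Comm. Pure Appl. Math. \textbf{74} (2021).
\bibitem[DV23]{DV} D.~Dereudre and T.~Vasseur, \emph{Number-rigidity and $\beta$-circular Riesz gas}, Ann. Probab. \textbf{51} (2023).
\bibitem[EHL21]{EHL} M.~Erbar, M.~Huesmann, and T.~Lebl\'e, \emph{The one-dimensional log-gas free energy has a unique minimizer}, Comm. Pure Appl. Math. \textbf{74} (2021).
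\bibitem[FdlL86]{FL} C.~Fefferman and R.~de la Llave, \emph{Relativistic stability of matter I}, Rev. Mat. Iberoam. \textbf{2} (1986).
\bibitem[Geo95]{Geo95} H.-O. Georgii, \emph{The equivalence of ensembles for classical systems of particles}, J. Stat. Phys. \textbf{80} (1995).
\bibitem[Geo11]{Geo} H.-O. Georgii, \emph{Gibbs measures and phase transitions}, 2nd ed., de Gruyter, Berlin, 2011.
\bibitem[GZ93]{GZ} H.-O. Georgii and H.~Zessin, \emph{Large deviations and the maximum entropy principle for marked point random fields}, Probab. Theory Related Fields \textbf{96} (1993).
\bibitem[Gin65]{Gin} J.~Ginibre, \emph{Reduced density matrices of quantum gases. I}, J. Math. Phys. \textbf{6} (1965).
\bibitem[HJJ22]{HJJ} C.~Hirsch, S.~Jansen, and P.~Jung, \emph{Large deviations in the quantum quasi-1D jellium}, Probab. Math. Phys. \textbf{3} (2022).
\bibitem[LR69]{LR} O.~E. Lanford and D.~Ruelle, \emph{Observables at infinity and states with short range correlations in statistical mechanics}, Comm. Math. Phys. \textbf{13} (1969).
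\bibitem[Leb16]{Leb16} T.~Lebl\'e, \emph{Logarithmic, Coulomb and Riesz energy of point processes}, J. Stat. Phys. \textbf{162} (2016).
\bibitem[Leb24]{Leb24} T.~Lebl\'e, \emph{DLR equations, number-rigidity and translation-invariance for the two-dimensional one-component plasma}, preprint, 2024.
\bibitem[LS17]{LS} T.~Lebl\'e and S.~Serfaty, \emph{Large deviation principle for empirical fields of Log and Riesz gases}, Invent. Math. \textbf{210} (2017).
\bibitem[Lew22]{Lew} M.~Lewin, \emph{Coulomb and Riesz gases: the known and the unknown}, J. Math. Phys. \textbf{63} (2022).
\bibitem[LL15]{LL} M.~Lewin and E.~H. Lieb, \emph{Improved Lieb--Oxford exchange-correlation inequality with a gradient correction}, Phys. Rev. A \textbf{91} (2015).
\bibitem[PS17]{PS} M.~Petrache and S.~Serfaty, \emph{Next order asymptotics and renormalized energy for Riesz interactions}, J. Inst. Math. Jussieu \textbf{16} (2017).
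\bibitem[SS12]{SS} E.~Sandier and S.~Serfaty, \emph{From the Ginzburg--Landau model to vortex lattice problems}, Comm. Math. Phys. \textbf{313} (2012).
\bibitem[SWY23]{SWY} M.~Sodin, A.~Wennman, and O.~Yakir, \emph{The random Weierstrass zeta function I. Existence, uniqueness, fluctuations}, J. Stat. Phys. \textbf{190} (2023).
\end{thebibliography}

\end{document}
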